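\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{tempelman}{Tempelman's theorem}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\frakM}{\mathfrak{M}}
\newcommand{\sz}{\mathfrak{s}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}
\newcommand{\dd}{\,{\rm d}}

\title[Polynomial Tempelman theorem]
{Polynomial version of Tempelman's theorem:\\ Convex sets and refining lattices}
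\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the maximal and pointwise polynomial ergodic theorems on $L^p$, $p>1$, for averages over
$\Lambda_n\cap K_n$, where $(\Lambda_n)$ is any increasing sequence of lattices and $(K_n)$ is any
increasing sequence of convex sets. For the convergence we assume that the inradii tend to infinity.
This extends Bourgain's theorem to all convex averaging sequences in $\ZZ^k$ and to actions of $\QQ^k$.
It also gives a polynomial form of Jessen's theorem on Riemann sums.
\end{abstract}

\maketitle

\section{Introduction}
Let $(X,\mathcal B,\mu)$ be a $\sigma$-finite measure space with a measure preserving action
$(T^h:h\in H)$ of an abelian group $H$. Suppose that $\Lambda_1\subseteq\Lambda_2\subseteq\ldots$ are
lattices of full rank in $\RR^k$, that $K_1\subseteq K_2\subseteq\ldots$ are bounded convex sets, and that
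\[
	F_n=\Lambda_n\cap K_n
\]
is nonempty. The sets $F_n$ form a F{\o}lner sequence in the group $G=\bigcup_n\Lambda_n$ as soon as
\begin{equation}
	\label{eq:inr}
	\text{the inradius of $K_n$ tends to infinity.}
\end{equation}
The ergodic theorem for regular F{\o}lner sequences \cite{tem} contains the following classical result.
\begin{tempelman}
	If $H=G$ and \eqref{eq:inr} holds, then for every $f\in L^p(X)$, $1\le p<\infty$, the averages
	$|F_n|^{-1}\sum_{x\in F_n}f\circ T^x$ converge almost everywhere.
\end{tempelman}
Nothing is assumed here about the shapes of the sets or the indices of the lattices. We ask whether the
same freedom is available for polynomial orbits. A map $P:G\to H$ is a \emph{polynomial of degree at
most $d$} if all its differences of order $d+1$ vanish. We set
\[
	A_nf=\frac1{|F_n|}\sum_{x\in F_n}f\circ T^{P(x)}.
\]
For $F_n=\{1,\ldots,n\}$ the convergence of $A_nf$ for $f\in L^p$, $p>1$, is Bourgain's theorem \cite{bou}.
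It was extended to cubes in $\ZZ^k$ in \cite{mt}, and to dilates of a fixed convex body in
\cite{mst,msz}. Rectangles with sides parallel to the axes, nested or not, were treated by Bourgain,
Mirek, Stein and Wright \cite{bmsw} for a single transformation, and recently by Hejna-{\L}y\.zwa, Kim,
Langowski, Mirek, Song and Wright \cite{hklmsw} in general. There is also an $L^2$ theorem over function
fields, due to L\^e and Lott \cite{ll}.

Although we have not seen our question recorded as a conjecture, these results leave it open in two
respects. First, convex sets may become thin in irrational or varying directions. For instance, the sets
$\{x\in\ZZ^2:0\le x_1\le n,\ |x_2-\sqrt2x_1|\le\log n\}$ occupy a vanishing proportion of any rectangle
containing them. Second, the lattice has always been fixed, which excludes groups such as $\ZZ[1/2]$,
$\QQ$ and number fields. We remove both restrictions.

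\begin{mainthm}
	\label{thm:A}
	For every $p\in(1,\infty]$ there is $C>0$, depending only on $p$, $k$ and $d$, such that for all
	$f\in L^p(X)$
	\[
		\Big\|\sup_{n\in\NN}|A_nf|\Big\|_{L^p}\le C\|f\|_{L^p}.
	\]
\end{mainthm}

Condition \eqref{eq:inr} is not needed for Theorem \ref{thm:A}. It enters in the second main result.

\begin{mainthm}
	\label{thm:B}
	Assume \eqref{eq:inr}. Then for every $f\in L^p(X)$, $1<p<\infty$, the averages $A_nf$ converge almost
	everywhere and in $L^p(X)$. If $G=\QQ^k$, $P(0)=0$ and $\mu(X)=1$, then the limit is the conditional
	expectation of $f$ with respect to the sets invariant under all $T^{P(x)}$.
\end{mainthm}

Jessen \cite{jes} showed that the Riemann sums of an integrable function converge almost everywhere along
any chain of divisors. By keeping the convex set fixed we obtain the corresponding statement for
polynomial curves and surfaces.

\begin{maincor}
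	\label{cor:C}
	Let $P:\RR^k\to\RR^m$ be a polynomial mapping, let $K\subset\RR^k$ be bounded and convex, and let
	$q_1<q_2<\ldots$ be positive integers with $q_n\mid q_{n+1}$. If $f\in L^p(\RR^m)$, $1<p<\infty$, then
	for almost every $x\in\RR^m$
	\[
		\lim_{n\to\infty}q_n^{-k}\sum_{t\in q_n^{-1}\ZZ^k\cap K}f(x+P(t))=\int_Kf(x+P(t))\dd t.
	\]
\end{maincor}

Theorems \ref{thm:A} and \ref{thm:B} fail for $p=1$, by \cite{bm}. Even for $d=1$, one cannot drop the
monotonicity of the sets \cite{adj} or that of the lattices \cite{rud} from Theorem \ref{thm:A}.

The proofs use the circle method and have to overcome three difficulties. First, there is no family of
dilations, and the Gauss sums change with $n$. In Section \ref{sec:2} we choose coordinates in which a
given frequency feels only polylogarithmically many steps of the sequence. In Section \ref{sec:3} we turn
this into a Littlewood--Paley theory by means of a random walk. Second, periodicity can be used only in
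those directions in which $F_n$ is extremely long. In Section \ref{sec:4} the steps in the remaining
directions are handled by the Rademacher--Menshov inequality. This division of scales goes back to
\cite{bou,lac}, and a two-parameter form with a mixed regime is in \cite{kmt}. Third, Weyl's inequality
fails when $F_n$ is short in some direction. In Section \ref{sec:5} we slice $F_n$ and show that all the
slices share a small set of relevant steps, so the cancellation between them is not lost.
Section \ref{sec:6} contains the proofs of the results stated above.

We do not know whether Theorems \ref{thm:A} and \ref{thm:B} hold for all increasing F{\o}lner sequences
with $|F_n-F_n|\le C|F_n|$.

\subsection{Notation}
We write $A\lesssim B$ if $A\le CB$, and $A\simeq B$ if $A\lesssim B\lesssim A$. Constants may depend on
$k$, $d$, the Lebesgue exponents and a small number $\varepsilon$, but not on the lattices, the convex sets
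or the number of terms in a sequence. Let $e(t)=e^{2\pi it}$. On a locally compact abelian group we write
$m(D)f=\calF^{-1}(m\calF f)$, and the \emph{symbol} of a measure $\lambda$ is the function
$\chi\mapsto\int\chi\dd\lambda$ on the dual group. Let $\Gamma_r=\{\beta\in\NN_0^r:1\le|\beta|\le d\}$ and
$P_r(t)=(t^\beta:\beta\in\Gamma_r)$. We identify $\zeta\in\RR^{\Gamma_r}$ with the polynomial
$\zeta(t)=\zeta\cdot P_r(t)$.

\section{Lattices and convex bodies}
\label{sec:2}
A \emph{pair} $(\Lambda,K)$ in $\RR^r$, $r\le k$, consists of a lattice of full rank and the closed unit
ball of a norm $\|\cdot\|_K$. Its \emph{lengths} $N_1\ge\ldots\ge N_r$ are the reciprocals of the successive
minima, and its \emph{size} is $\sz=\vol K/\covol\Lambda$. By the theorems of Minkowski and Mahler (see
\cite[Chapters V and VIII]{cas}), $\Lambda$ has a \emph{reduced} basis $v_1,\ldots,v_r$, which means that
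\begin{equation}
	\label{eq:red}
	\Big\|\sum_it_iv_i\Big\|_K\simeq\max_i\frac{|t_i|}{N_i},
	\qquad
	\operatorname{span}\{x\in\Lambda:\|x\|_K\le1/L\}=\operatorname{span}\{v_i:N_i\ge L\}
\end{equation}
for all $t\in\RR^r$ and $L>0$. In particular, the projection of the pair modulo
$\operatorname{span}(v_1,\ldots,v_j)$ has size comparable to $\prod_{i>j}N_i$.

A \emph{chain} is a finite sequence of pairs $(\Lambda_n,K_n)$, $n=0,1,\ldots$, increasing in both entries.
We write $\|\cdot\|_n$ and $\sz_n$ for the norms and the sizes. The lengths do not decrease along a chain.

Let $\{0\}=V_0\subset\ldots\subset V_r=\RR^r$ be a complete flag of subspaces spanned by vectors from
$\Lambda_0$. We say that linear maps $y_n=(y_{n,1},\ldots,y_{n,r})$ are \emph{coordinates} for the chain if
$y_{n,i}$ vanishes on $V_{i-1}$,
\begin{equation}
	\label{eq:coord}
	\max_i|y_{n,i}(x)|\le\|x\|_n\le3^k\max_i|y_{n,i}(x)|,
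\end{equation}
and each step $n$, that is, the passage from $n-1$ to $n$, is of one of three kinds.
\begin{itemize}
	\item An \emph{idle step}: $\Lambda_n=\Lambda_{n-1}$ and $y_n=y_{n-1}$.
	\item A \emph{real step of type $i$}: $\Lambda_n=\Lambda_{n-1}$, $y_{n,l}=y_{n-1,l}$ for $l\ne i$, and
	$|y_{n,i}|\le\frac12|y_{n-1,i}|$ on $V_i$.
	\item A \emph{lattice step of type $i$}: $y_n=y_{n-1}$, the index $[\Lambda_n:\Lambda_{n-1}]$ is prime, and
	$i$ is the least number with $\Lambda_n\cap V_i\ne\Lambda_{n-1}\cap V_i$.
\end{itemize}

\begin{lemma}
	\label{lem:coord}
	For every chain and every flag as above, one can insert additional pairs between the given ones so that
	the new chain has coordinates. If the sizes of the projections modulo $V_j$ differ by a factor of at most
	$S$, then there are $O(1+\log S)$ steps of type greater than $j$.
\end{lemma}
\begin{proof}
	Fix $e_i\in V_i\setminus V_{i-1}$ and let $\rho_{n,i}$ be the distance from $e_i$ to $V_{i-1}$ in the norm
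	$\|\cdot\|_n$. Between two consecutive pairs we first enlarge the lattice by steps of prime index. Then we
	enlarge the body through the convex hulls of $K_{n-1}\cup(K_n\cap V_i)$, $i=1,\ldots,r$. The $i$th hull has
	the same intersection with $V_i$ as $K_n$, and the same projection modulo $V_i$ as $K_{n-1}$. Hence, in
	the new chain, at most one of the numbers $\rho_{n,i}$ changes at each step.

	For each $i$, split the indices into maximal intervals on which $a=\lfloor\log_2\rho_{n,i}\rfloor$ is
	constant. By the Hahn--Banach theorem there is a functional which vanishes on $V_{i-1}$, equals $2^a$ at
	$e_i$, and is dominated by the last norm of the interval. We take it as $y_{n,i}$ on the whole interval.
	Only the second inequality in \eqref{eq:coord} remains to be checked. Let $x\in V_i$ and
	$\max_l|y_{n,l}(x)|\le1$. We can move $x$ into $V_{i-1}$ by subtracting a vector of norm at most $2$, after
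	which its coordinates are at most $3$. Thus $\|x\|_n\le3^i-1$ by induction.

	Finally, the covolume of the image of $\Lambda_n$ under $(y_{n,i}:i>j)$ is comparable to the reciprocal of
	the size of the projection. It is at least halved at each step of type greater than $j$, and is unchanged
	at the other steps.
\end{proof}

In the next two lemmas we fix a chain with coordinates. For a real step $n$ of type $i$, let $u_n\in V_i$ be
the vector with $y_{n,i}(u_n)=1$ and $y_{n,l}(u_n)=0$ for $l\neq i$.

\begin{lemma}
	\label{lem:real}
	For every index $b$ and every $j\ge1$ we have $\sum_{n\le b}\min\{1,2^j\|u_n\|_b\}\lesssim j^k$, where
	the sum runs over the real steps.
\end{lemma}
\begin{proof}
	By a dyadic decomposition it suffices to show that, for each $m\in\NN$, we have
	$\|u_n\|_b\lesssim2^{-m/2}$ with $O(m^k)$ exceptions. The types of the real steps up to $b$ form a word.
	Call a position \emph{good} if it is immediately followed by $m$ consecutive subwords which all use the
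	same set of letters $S$, and its own letter belongs to $S$.

	Let $n$ be good. The coordinates with indices outside $S$ do not change during these subwords, and they
	vanish at $u_n$. Across each subword the remaining coordinates of $u_n$ are multiplied by an upper
	triangular matrix. Its entries are $O(1)$ by \eqref{eq:coord}, and its diagonal entries are at most $1/2$
	in modulus. A product of $m$ such matrices has norm $O(m^k2^{-m})$, so $\|u_n\|_b\lesssim2^{-m/2}$.

	Let $B_i$ be the largest number of positions that are not good in a word with at most $i$ different
	letters. Starting from the right, cut off shortest subwords containing all the letters, at most $m$ times.
	Each consists of one letter followed by a word with fewer letters. If we obtain $m$ of them, then all
	positions to their left are good. Otherwise the remainder has fewer letters. Therefore
	$B_i\le m(B_{i-1}+1)$, and $B_0=0$.
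\end{proof}

\begin{lemma}
	\label{lem:lat}
	Let $Z\ge2$ be an integer and $r_0\le r$. For each lattice step $n$ of type at most $r_0$ one can choose
	$u_n\in(\Lambda_n\cap V_{r_0})\setminus\Lambda_{n-1}$ so that for all $b$ and all $1\le q\le Z$
	\[
		\#\{n\le b:u_n\notin q\Lambda_b\}\lesssim(\log Z)^2.
	\]
\end{lemma}
\begin{proof}
	After intersecting with $V_{r_0}$ we may assume that $r_0=r$. Let $\ell=[\Lambda_n:\Lambda_{n-1}]$ and
	write $\operatorname{lcm}(1,\ldots,Z)=\ell^aq'$ with $\ell\nmid q'$. Choose
	$u\in\Lambda_n\setminus\Lambda_{n-1}$ which minimizes $\inf\{b\ge n:u\in\ell^a\Lambda_b\}$, and set $u_n=q'u$.
	If $n\le b$ and $u_n\notin q\Lambda_b$, then $\ell\mid q$ and $u\notin\ell^a\Lambda_b$. By minimality, no
	element of $\Lambda_n\setminus\Lambda_{n-1}$ lies in $\ell^a\Lambda_b$. Thus $\Lambda_{n-1}$ and $\Lambda_n$
	have different images in $\Lambda_b/\ell^a\Lambda_b$. For each prime $\ell\mid q$ this happens at most
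	$ra\le r\log_2Z$ times.
\end{proof}

We also need some standard facts about exponential sums. A \emph{weight} for a pair $(\Lambda,K)$ is a
function $w$ supported in $CK$ whose supremum, and whose Lipschitz constant for $\|\cdot\|_K$, are $O(1)$.
The \emph{denominator} of a polynomial $\alpha$ is the least $q\in\NN$ such that $q\alpha$ has integer
coefficients with respect to a basis of $\Lambda$. In that case $e(\alpha)$ is $q\Lambda$-periodic on
$\Lambda$, and we denote its mean value by $S(\alpha)$. Let $|\theta|_K=\sup_K|\theta|$. The \emph{height}
of $(\alpha,\theta)$ is $\max\{q,|\theta|_K\}$; it does not decrease along a chain. By John's theorem and the
equivalence of norms on polynomials,
\begin{equation}
	\label{eq:markov}
	|\partial_u\theta|_{CK}\lesssim\|u\|_K|\theta|_K.
\end{equation}
For $\zeta,\theta\in\RR^{\Gamma_r}$ we set
\begin{equation}
	\label{eq:m}
	m(\zeta)=\frac1\sz\sum_{t\in\Lambda}w(t)e(\zeta(t)),\qquad
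	I(\theta)=\frac1{\vol K}\int w(t)e(\theta(t))\dd t.
\end{equation}

\begin{lemma}
	\label{lem:weyl}
	There is $C_0$ such that the following hold for $0<\delta\le1/2$.
	\begin{enumerate}
		\item[(i)] If $|S(\alpha)I(\theta)|\ge\delta$, then $(\alpha,\theta)$ has height at most $\delta^{-C_0}$.
		\item[(ii)] If $N_r\ge\delta^{-C_0}$ and $|m(\zeta)|\ge\delta$, then $\zeta=\alpha+\theta$ for some
		$(\alpha,\theta)$ of height at most $\delta^{-C_0}$.
		\item[(iii)] If $(\alpha,\theta)$ has height $h\le N_r$, then
		$|m(\alpha+\theta)-S(\alpha)I(\theta)|\lesssim h^2/N_r$.
	\end{enumerate}
\end{lemma}
\begin{proof}
	We work in a reduced basis and use the following form of Weyl's inequality. It is the case of the circle in
	\cite[Theorem 8.6]{gt}, as corrected in the erratum. If the mean of $e(\zeta)$ over
	$\prod_i\{1,\ldots,N_i'\}$ is at least $\delta$ in modulus and all $N_i'\ge\delta^{-C}$, then there is
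	$1\le q\le\delta^{-C}$ with $\operatorname{dist}(q\zeta_\beta,\ZZ)\le\delta^{-C}(N')^{-\beta}$ for all
	$\beta\in\Gamma_r$.

	Letting $N_i'\to\infty$ we get the bound for the denominator in (i). The bound for $\theta$ follows from
	van der Corput's estimate $|I(\theta)|\lesssim|\theta|_K^{-1/d}$, see \cite[Proposition 2.1]{sw}. For (ii),
	cover the support of $w$ by disjoint boxes whose sides are a small multiple of $\delta N_i$. On one of
	them the mean of $e(\zeta)$ is $\gtrsim\delta$. We apply Weyl's inequality there and translate back, which
	preserves the denominator and, up to a factor $\delta^{-C}$, the bounds for the coefficients. For (iii), on
	each coset of $q\Lambda$ compare the sum of $w\,e(\theta)$ with the integral. This function has Lipschitz
	constant $O(h)$, and $q\Lambda$ has a fundamental cell of diameter $O(h/N_r)$.
\end{proof}

\section{Some martingale estimates}
\label{sec:3}
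In this section we work on a second countable locally compact abelian group $Y$, all sequences are finite,
and all exponents lie in $(1,\infty)$. For a sequence of multipliers $(a_n)$, let $\calV_p(a_n)$ be the norm
of $(g_n)\mapsto(a_n(D)g_n)$ on $L^p(Y;\ell^2)$. Thus $\calV_2(a_n)=\sup_n\|a_n\|_\infty$, and
$\calV_p=\calV_{p'}$ by duality and reflection.

A \emph{clock} is a sequence of functions $\psi_n:\widehat Y\to[0,1]$ such that each $1-\psi_n$ is the symbol
of a symmetric probability measure. Fix a constant $B\ge1$, on which the implied constants may depend. We say
that sets $\Omega_n\subseteq\widehat Y$ are \emph{detected at level} $j\in\NN$ if there is a clock such that
\begin{equation}
	\label{eq:det}
	\psi_n\ge1-2^{-j}\quad\text{and}\quad\psi_1+\ldots+\psi_n\le Bj^B\qquad\text{on }\Omega_n.
\end{equation}
The first lemma is an application of Rota's dilation \cite{rot}, as in \cite[Chapter IV]{ste}.

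\begin{lemma}
	\label{lem:rota}
	Given a clock and $\tau>0$, let $\sigma_n=\exp(-\tau(\psi_1+\ldots+\psi_n))$ and
	$\Delta_n=\sigma_{n-1}-\sigma_n$. Then $\calV_p(\sigma_{n-1})\le C_p$ and
	\[
		\Big\|\sup_b\Big|\sum_{n\le b}\Delta_n(D)g_n\Big|\Big\|_{L^p}\le C_p\|(g_n)\|_{L^p(\ell^2)},
		\qquad
		\|(\Delta_n(D)f)\|_{L^p(\ell^2)}\le C_p\|f\|_{L^p}.
	\]
\end{lemma}
\begin{proof}
	The function $\exp(-\tau\psi_n/2)$ is the symbol of a symmetric probability measure $\kappa_n$. Consider
	the space of points $(x,z_1,z_2,\ldots)$ with the product of Haar measure and the measures $\kappa_n$. Let
	$E_n$ be the conditional expectation with respect to $x+z_1+\ldots+z_n,z_{n+1},z_{n+2},\ldots$. These
	$\sigma$-algebras decrease. For a function $g$ of $x$ alone,
	\[
		E_ng=(\kappa_1*\ldots*\kappa_n*g)(x+z_1+\ldots+z_n),
	\]
	and the integral of this over all $z_i$ is $\sigma_n(D)g(x)$. The first two estimates now follow from
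	Stein's inequality $\|(E_ng_n)\|_{L^p(\ell^2)}\le C_p\|(g_n)\|_{L^p(\ell^2)}$ and from the inequalities of
	Doob and Burkholder for the martingale differences $(E_{n-1}-E_n)g_n$. The third follows from the second
	by duality.
\end{proof}

\begin{proposition}
	\label{prop:clock}
	\textup{(i)} If the sets $\Omega_n$ are detected at level $j$ and $\calF f_n$ vanishes outside $\Omega_n$, then
	\[
		\Big\|\sup_b\Big|\sum_{n\le b}f_n\Big|\Big\|_{L^2}\lesssim j^B\Big(\sum_n\|f_n\|_{L^2}^2\Big)^{1/2}.
	\]
	\textup{(ii)} Suppose that $|d_n|\le B$ and that, for every $j$, the sets $\{|d_n|>2^{-j}\}$ are detected at
	level $j$. If $p=q=2$, or if $p$ lies strictly between $2$ and $q$, then
	\[
		\Big\|\sup_b\Big|\sum_{n\le b}d_n(D)f\Big|\Big\|_{L^p}\lesssim\big(1+\calV_q(d_n)\big)\|f\|_{L^p}.
	\]
\end{proposition}
\begin{proof}
	For (i) take $\tau=1/(Bj^B)$. Then $\Delta_n\gtrsim\tau$ on $\Omega_n$, and we apply Lemma \ref{lem:rota}
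	with $\calF g_n=\calF f_n/\Delta_n$.

	For (ii) we use the clock of level $j$ with $l=\lceil\sqrt j\rceil$ and $\tau=2^{-l}/(Bj^B)$. Let
	\[
		h_n=\frac1{1-e^{-\tau}}\sum_{i=0}^{l-1}(1-\sigma_{n-1})^i,\qquad\chi_n^j=(h_n\Delta_n)^2,\qquad\chi_n^0=0.
	\]
	Since
	\[
		h_n\Delta_n=\frac{1-e^{-\tau\psi_n}}{1-e^{-\tau}}\big(1-(1-\sigma_{n-1})^l\big),
	\]
	we have $0\le\chi_n^j\le1$, and $1-\chi_n^j\lesssim2^{-j}$ wherever \eqref{eq:det} holds. Hence
	$|d_n(1-\chi_n^j)|\lesssim2^{-j}$ everywhere. By Lemma \ref{lem:rota}, $\calV_q(h_n)\le C^{\sqrt j}$, and
	for any multipliers $a_n$ and any exponent $q$
	\[
		\Big\|\sup_b\Big|\sum_{n\le b}(a_n\chi_n^j)(D)f\Big|\Big\|_{L^q}\le C^{\sqrt j}\calV_q(a_n)\|f\|_{L^q}.
	\]
	Now write $d_n=\sum_{j\ge1}d_n(\chi_n^j-\chi_n^{j-1})$. The $j$th term contributes at most
	$C^{\sqrt j}\calV_q(d_n)$ on $L^q$. On $L^2$ it contributes at most $C^{\sqrt j}2^{-j}$, because
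	\[
		\chi_n^j-\chi_n^{j-1}=\chi_n^j(1-\chi_n^{j-1})-\chi_n^{j-1}(1-\chi_n^j).
	\]
	It remains to interpolate and to sum over $j$.
\end{proof}

For short sums we use the Rademacher--Menshov inequality in the form
\begin{equation}
	\label{eq:rm}
	\Big\|\sup_{b\le J}\Big|\sum_{n=1}^bf_n\Big|\Big\|_{L^p}
	\lesssim\log(2+J)\max_{\epsilon_n\in\{0,\pm1\}}\Big\|\sum_{n=1}^J\epsilon_nf_n\Big\|_{L^p}.
\end{equation}
It follows from Khintchine's inequality and the numerical inequality
\[
	\sup_{0\le n<2^s}|a_n-a_0|\le2\sqrt2\sum_{i=0}^s\Big(\sum_{j=1}^{2^{s-i}}|a_{j2^i}-a_{(j-1)2^i}|^2\Big)^{1/2},
\]
for which see \cite[proof of Lemma 3.1]{kmt}.

\section{Multi-frequency estimates}
\label{sec:4}
Fix an integer $\nu\ge2$ and a smooth even function $\eta_0$ with
$\ind{[-1/4,1/4]}\le\eta_0\le\ind{[-1/2,1/2]}$. Let $R\ge10$ be an integer, let $Q=R!$, and let
\begin{equation}
	\label{eq:rho}
	0<\varrho\le(4\nu R^{2\nu})^{-1}.
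\end{equation}
We shall use the Ionescu--Wainger theorem \cite{iw} in its version for canonical fractions
\cite{kmpww,kmsz}: under \eqref{eq:rho}, the multiplier $\sum_{a/q}\eta_0((\xi-a/q)/\varrho)$, summed over
all rationals with denominator at most $R$, has norm $O(R^\varepsilon)$ on $\ell^{2\nu}(\ZZ)$ for every
$\varepsilon>0$.

A \emph{profile} on $\RR^r$ is a function supported in $[-2,2]^r$ with $C^1$ norm $O(1)$. In this section we
are given:
\begin{itemize}
	\item a chain in $\RR^r$ with coordinates $y_n$, such that $\ZZ^r\subseteq\Lambda_0$;
	\item a number $r'\le r$ such that $V_{r'}=\RR^{r'}\times\{0\}$ and only $O(R^2)$ steps have type greater
	than $r'$;
	\item a profile $W$ and vectors $o_n=O(1)$ in $\RR^r$, where the $i$th entry of $o_n$ changes only at real
	steps of type $i$.
\end{itemize}
Let $\Gamma=\Gamma_r$, and let $\Gamma'$ consist of those $\beta\in\Gamma$ with
$\beta_1+\ldots+\beta_{r'}\ge1$. Let $\calR$ be the set of $\alpha\in\QQ^\Gamma$ each of whose entries has
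denominator at most $R$. We denote by $S_n(\alpha)$ the mean of $e(\alpha)$ on $\Lambda_n$, and we set
\begin{gather*}
	I_n(\theta)=|\det y_n|\int W(o_n+y_n(t))e(\theta(t))\dd t,\qquad
	\eta(\theta)=\prod_{\beta\in\Gamma'}\eta_0(Q\theta_\beta/\varrho)
	\prod_{\beta\in\Gamma\setminus\Gamma'}\eta_0(\theta_\beta/\varrho),\\
	M_n(\zeta)=\sum_{\alpha\in\calR}S_n(\alpha)I_n(\zeta-\alpha)\eta(\zeta-\alpha),\qquad
	\Omega_n^j=\{\zeta:|M_n(\zeta)-M_{n-1}(\zeta)|>2^{-j}\}.
\end{gather*}
For each $\zeta$ at most one term of the sum is nonzero. Let $\HH\subset\QQ^\Gamma$ be the lattice generated
by $\ZZ^\Gamma$ and all the sets $P_r(\Lambda_n)$. The functions $M_n$ are periodic under the dual lattice
$\HH^*\subseteq\ZZ^\Gamma$, so they are multipliers on $\HH$.

\begin{theorem}
	\label{th:multi}
	If $(2\nu)'<p<2\nu$ and $\varepsilon>0$, then
	\begin{equation}
		\label{eq:multi1}
		\Big\|\sup_n|M_n(D)f|\Big\|_{\ell^p(\HH)}\lesssim R^\varepsilon\|f\|_{\ell^p(\HH)}.
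	\end{equation}
	If $j\in\NN$ and $\calF f_n$ vanishes outside $\Omega_n^j$, then
	\begin{equation}
		\label{eq:multi2}
		\Big\|\sup_b\Big|\sum_{n\le b}f_n\Big|\Big\|_{\ell^2(\HH)}
		\lesssim j^C(\log R)\Big(\sum_n\|f_n\|_{\ell^2(\HH)}^2\Big)^{1/2}.
	\end{equation}
\end{theorem}

We first describe the increments $d_n(\alpha,\theta)=S_n(\alpha)I_n(\theta)-S_{n-1}(\alpha)I_{n-1}(\theta)$,
which vanish at the idle steps.

\begin{lemma}
	\label{lem:incr}
	Suppose that $|d_n(\alpha,\theta)|>2^{-j}$. Then $(\alpha,\theta)$ has height at most $2^{Cj}$ for the pair
	$(\Lambda_{n-1},K_{n-1})$. If $n$ is a real step, then $|\partial_{u_n}\theta|_{K_n}\gtrsim2^{-j}$. If $n$ is
	a lattice step, then no element of $\Lambda_n\setminus\Lambda_{n-1}$ is a period of $e(\alpha)$ on $\Lambda_n$.
\end{lemma}
\begin{proof}
	The first assertion follows from Lemma \ref{lem:weyl}(i) and the monotonicity of the height. Next, write
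	$I_n(\theta)=\int W(y)e(\theta(t_n(y)))\dd y$ with $t_n(y)=y_n^{-1}(y-o_n)$. At a real step the points
	$t_n(y)$ and $t_{n-1}(y)$ lie in $CK_n$ and differ by a multiple of $u_n$, which must be $O(1)$. Hence
	$|I_n(\theta)-I_{n-1}(\theta)|\lesssim|\partial_{u_n}\theta|_{K_n}$. At a lattice step, a period lying outside
	$\Lambda_{n-1}$ would generate $\Lambda_n/\Lambda_{n-1}$ and give $S_n(\alpha)=S_{n-1}(\alpha)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:multi}]
	The proof has five steps.

	\medskip\noindent
	{\bf The clocks.} Fix $j\in\NN$ and $r_0\in\{r',r\}$, and apply Lemma \ref{lem:lat} with $Z=2^{Cj}$. For a
	lattice step of type at most $r_0$, let $\psi_n(\alpha,\theta)$ be $0$ if $u_n$ is a period of $e(\alpha)$ on
	$\Lambda_n$, and $1$ otherwise. For a real step of type at most $r_0$, let
	\[
		\psi_n(\alpha,\theta)=1-\exp\Big(-\frac{2^{C'j}}{\vol K_n}\int_{K_n}|\partial_{u_n}\theta|^2\Big)
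	\]
	with a large constant $C'$. For the other steps let $\psi_n=0$. If $n$ has type at most $r_0$ and
	$|d_n(\alpha,\theta)|>2^{-j}$, then
	\begin{equation}
		\label{eq:clock}
		\psi_n(\alpha,\theta)\ge1-2^{-j},\qquad\sum_{i\le n}\psi_i(\alpha,\theta)\lesssim j^{k+2}.
	\end{equation}
	Indeed, the first inequality follows from Lemma \ref{lem:incr}. By the height bound in that lemma and by
	Lemma \ref{lem:lat}, the lattice steps $i<n$ contribute $O(j^2)$ to the sum. For the real steps $i<n$,
	\eqref{eq:markov} gives $\psi_i\le\min\{1,2^{Cj}\|u_i\|_{n-1}\}$, and we use Lemma \ref{lem:real}. Taking
	$r_0=r$ we see in particular that each point belongs to $O(j^{k+2})$ of the sets $\Omega_n^j$.

	\medskip\noindent
	{\bf The model group.} Let $Y_1=\RR^\Gamma\times(\HH/Q\ZZ^\Gamma)$, with the probability Haar measure on the
	second factor. Its characters are given by $\theta\in\RR^\Gamma$ and $\alpha\in Q^{-1}\ZZ^\Gamma/\HH^*$.
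	The sequence $(\psi_n)$ with $r_0=r$ is a clock on $Y_1$. Indeed, $1-\psi_n$ is the symbol either of a
	Gaussian measure, or of the Haar measure on the subgroup of $\HH/Q\ZZ^\Gamma$ generated by the vectors
	\begin{equation}
		\label{eq:g}
		g=P_r(t+u_n)-P_r(t),\qquad t\in\Lambda_n.
	\end{equation}
	The function $S_nI_n$ is the symbol of a measure $\lambda_n$. Replacing $W$ by a fixed smooth bump function
	majorizing $|W|$, we get positive measures $\lambda_n^+\ge|\lambda_n|$ of mass $O(1)$, to which
	\eqref{eq:clock} applies as well.

	We use the bootstrap of \cite{nsw,dr}. By Proposition \ref{prop:clock}(ii), the maximal operator of
	$(\lambda_n^+)$ is bounded on $L^2$. Suppose that it is bounded on $L^p$. Interpolation between
	$L^1(\ell^1)$ and $L^p(\ell^\infty)$ gives $\calV_q=O(1)$ for both sequences of measures, where
	$1/q=1/2+1/(2p)$. The proposition then bounds the maximal operator for all exponents in $(q,2]$. By
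	iteration and duality, $\calV_q=O(1)$ for all $q\in(1,\infty)$. One more application of the proposition
	shows that the operators $\sum_n\epsilon_nd_n(D)$, $|\epsilon_n|\le1$, are uniformly bounded on
	$L^{2\nu}(Y_1)$.

	\medskip\noindent
	{\bf Sampling.} We transfer these bounds to $\HH$ by an identity for even moments, as in \cite{kmtao,tao}.
	Let $\Phi(x,z)=\sum_{\alpha\in\calR/\HH^*}g_\alpha(x)e(\alpha\cdot z)$, where the $g_\alpha$ are Hilbert
	space valued Schwartz functions with spectrum in $[-\varrho/2,\varrho/2]^\Gamma$. Then
	\begin{equation}
		\label{eq:samp}
		\covol(\HH)\sum_{h\in\HH}|\Phi(h,h)|^{2\nu}=\|\Phi\|_{L^{2\nu}(Y_1)}^{2\nu}.
	\end{equation}
	To see this, expand $|\Phi|^{2\nu}$ into terms $g(x)e(\alpha'\cdot z)$. The spectrum of $g$ lies in
	$[-\nu\varrho,\nu\varrho]^\Gamma$, and the entries of $\alpha'$ have denominators at most $R^{2\nu}$. By
	\eqref{eq:rho} and Poisson summation, such a term contributes $\int g$ to both sides if $\alpha'\in\HH^*$,
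	and zero otherwise.

	For a finitely supported $f$ take $\calF g_\alpha(\theta)=\covol(\HH)\eta(\theta)\calF f(\alpha+\theta)$. Then
	$\Phi(h,h)=\Pi(D)f(h)$ with $\Pi=\sum_{\alpha\in\calR}\eta(\cdot-\alpha)$, and $M_n(D)f(h)$ is the value of
	$(S_nI_n)(D)\Phi$ at $(h,h)$. On each coset of $\ZZ^\Gamma$ the operator $\Pi(D)$ is a tensor product of
	Ionescu--Wainger operators, so its norm on $\ell^{2\nu}$, and hence on $\ell^{2\nu}(\ell^2)$, is
	$O(R^\varepsilon)$. By \eqref{eq:samp}, duality and interpolation, for $(2\nu)'\le p\le2\nu$ and
	$|\epsilon_n|\le1$ we get
	\begin{equation}
		\label{eq:unc}
		\calV_p(M_n)+\Big\|\sum_n\epsilon_n(M_n-M_{n-1})(D)\Big\|_{\ell^p\to\ell^p}\lesssim R^\varepsilon.
	\end{equation}
	We now write $M_b=M_0+\sum_{1\le n\le b}(M_n-M_{n-1})$, and split this sum and the one in \eqref{eq:multi2}
	according to the type of the step.

	\medskip\noindent
	{\bf Steps of type greater than $r'$.} There are $O(R^2)$ of them. Their contribution to \eqref{eq:multi1}
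	is controlled by \eqref{eq:rm} and \eqref{eq:unc}. Their contribution to \eqref{eq:multi2} is controlled by
	\eqref{eq:rm}, Plancherel's theorem and the bound for the overlap of the sets $\Omega_n^j$.

	\medskip\noindent
	{\bf Steps of type at most $r'$.} Here we use periodicity, through a partial form of the sampling principle
	of \cite{msw}. Let
	\[
		Y_2=(\HH\times\RR^{\Gamma'})/\{(g,-g):g\in Q\ZZ^{\Gamma'}\},
	\]
	with Haar measure given by counting measure and $Q^{-|\Gamma'|}\dd x$ on $\HH\times[0,Q)^{\Gamma'}$. Its
	characters are the pairs $(\zeta,\theta')\in\widehat\HH\times\RR^{\Gamma'}$ with
	$\zeta_\beta-\theta'_\beta\in Q^{-1}\ZZ$ for $\beta\in\Gamma'$. Let
	$\omega(\theta')=\prod_{\beta\in\Gamma'}\eta_0(Q\theta'_\beta)$. If $\zeta=\alpha+\theta$ with
	$\alpha\in\calR$ and $\eta(\theta)\ne0$, then the only character $(\zeta,\theta')$ with $\omega(\theta')\ne0$
	has $\theta'=\theta|_{\Gamma'}$, and $\omega(\theta')=1$ for it. Set
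	\[
		Uf(h,x)=\sum_{g\in Q\ZZ^{\Gamma'}}f(h+g)\prod_{\beta\in\Gamma'}(\calF^{-1}\eta_0)\big((x_\beta-g_\beta)/Q\big).
	\]
	Both $U$ and $U^*$ are dominated by positive operators of norm $O(1)$ on every $L^p$. By Poisson summation,
	$\calF(Uf)(\zeta,\theta')=\omega(\theta')\calF f(\zeta)$. Consequently,
	\[
		(M_n-M_{n-1})(D)=U^*\tilde d_n(D)U,\qquad\text{where}\quad
		\tilde d_n(\zeta,\theta')=(M_n-M_{n-1})(\zeta)\,\omega(\theta'),
	\]
	and $f_n=U^*Uf_n$ for the functions in \eqref{eq:multi2}. Since $\HH$ is a discrete subgroup of $Y_2$ and
	$\omega$ is the symbol of a measure of norm $O(1)$, \eqref{eq:unc} gives
	$\calV_{2\nu}(\tilde d_n)\lesssim R^\varepsilon$.

	It remains to realize the clock with $r_0=r'$ on $Y_2$. As $u_n\in V_{r'}$, the polynomial
	$\partial_{u_n}\theta$ depends only on $\theta|_{\Gamma'}$, so for a real step we take a Gaussian measure on
	$\RR^{\Gamma'}$. For a lattice step the vectors \eqref{eq:g} lie in $\HH\cap\RR^{\Gamma'}$, and we take the
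	Haar measure on the finite subgroup of $Y_2$ generated by the points $(g,-g)$. The character
	$(\alpha+\theta,\theta|_{\Gamma'})$ equals $e(\alpha\cdot g)$ at $(g,-g)$. Thus, by \eqref{eq:clock}, the sets
	$\{(\zeta,\theta'):\zeta\in\Omega_n^j,\ \omega(\theta')\ne0\}$ are detected at level $j$. We complete the
	proof by applying Proposition \ref{prop:clock}(ii) to $(\tilde d_n)$ and Proposition \ref{prop:clock}(i)
	to $(Uf_n)$.
\end{proof}

\section{Maximal inequality for smooth weights}
\label{sec:5}
Consider a chain in $\RR^k$ whose lattices are contained in $\ZZ^k$ and whose lengths are at least $1$. A
\emph{smooth weight} is a function $w_n$ supported in $K_n$ with
$|\partial_{x_1}\cdots\partial_{x_l}w_n|\le1$ for all $x_1,\ldots,x_l\in K_n$ and $0\le l\le k+2$. Let $m_n$ be
the corresponding multiplier \eqref{eq:m} on $\ZZ^{\Gamma_k}$. Let $\frakM(Z)$ be the compact subset of
$(\RR/\ZZ)^{\Gamma_k}$ formed by the sums $\alpha+\theta$, where $(\alpha,\theta)$ has height at most $Z$ for
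the first pair of the chain.

\begin{theorem}
	\label{th:smooth}
	For every $p\in(1,\infty)$,
	\begin{equation}
		\label{eq:smooth}
		\Big\|\sup_n|m_n(D)f|\Big\|_{\ell^p}\lesssim\|f\|_{\ell^p}.
	\end{equation}
	Moreover, for every $\varepsilon>0$ there is $Z=Z(\varepsilon,k,d)$ such that, if all the lengths are at
	least $Z$ and $\calF f$ vanishes on $\frakM(Z)$, then
	\begin{equation}
		\label{eq:minor}
		\Big\|\sup_n|m_n(D)f|\Big\|_{\ell^2}\le\varepsilon\|f\|_{\ell^2}.
	\end{equation}
\end{theorem}
\begin{proof}
	Choose $\nu$ with $(2\nu)'<p<2\nu$, and then a large integer $A=A(k,d,\nu)$. For each \emph{level}
	$s\in\NN$ we set $R=2^{As}$ and $L_i=R^{A^i}$ for $0\le i\le k+1$. We shall construct approximations $m_n^s$
	with
	\begin{equation}
		\label{eq:approx}
		\|m_n-m_n^s\|_\infty\lesssim2^{-s}.
	\end{equation}
	The construction is linear in $w_n$, and applies to all weights in the sense of Section \ref{sec:2} which
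	are supported in $2\cdot3^kK_n$.

	\medskip\noindent
	{\bf The blocks.} Split the indices into $O(s)$ intervals on which the numbers
	$\lfloor\log_2\min\{N_i,L_{k+1}\}\rfloor$, $1\le i\le k$, and $r'=\#\{i:N_i\ge L_{k+1}R!\}$ are constant. On
	such an interval, one of the $k+1$ ranges $[L_{i-1},L_i)$ contains no length. Let $L=L_i$ for the first such
	range, let $\varrho=L^{-1/2}$, and let $r=\#\{i:N_i\ge L\}$. Then \eqref{eq:rho} holds, and
	\begin{equation}
		\label{eq:gap}
		R\le L^{1/A},\qquad N_i<L^{1/A}\quad\text{for }i>r.
	\end{equation}
	Let $E'\subseteq E$ be the spans of the first $r'$ and the first $r$ vectors of a reduced basis. By
	\eqref{eq:red} these spaces increase with $n$, so they are constant on the interval. The projections of the
	pairs modulo $E$ have comparable sizes. Hence the projected lattice changes $O(1)$ times, and we cut the
	interval at those places. We call the resulting intervals \emph{blocks}. Within a block the projected bodies
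	are nested and have comparable volumes, so each lies in a bounded multiple of the first.

	\medskip\noindent
	{\bf The approximation.} Fix a block and a reduced basis $v_1,\ldots,v_k$ of its first pair; in this step
	$N_i$ denotes the lengths of that pair. Let $v(t)=\sum_{i\le r}t_iv_i$, and let $(\Lambda_n',K_n')$ be the
	preimage of $(\Lambda_n,K_n)$ under $v$. It is a pair in $\RR^r$ whose lengths are at least $L$, and
	$\ZZ^r\subseteq\Lambda_n'$. The lattice $\Lambda_n$ is the disjoint union of the sets $c+v(\Lambda_n')$, where
	$c=\sum_{i>r}c_iv_i$ and $c_i\in\ZZ$. Only those with $|c_i|\le CN_i$ can meet $2\cdot3^kK_n$. Let $\calC$ be
	the set of these $c$. Then $\|c\|_n\lesssim1$, and $\sz_n$ is comparable to $|\calC|$ times the size of
	$(\Lambda_n',K_n')$. With $\xi_c(t)=\xi(c+v(t))-\xi(c)$ we have
	\[
		m_n(\xi)=\frac1{\sz_n}\sum_{c\in\calC}e(\xi(c))\sum_{t\in\Lambda_n'}w_n(c+v(t))e(\xi_c(t)).
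	\]
	We define $m_n^s$ by replacing the inner sum by
	\[
		\sum_{\alpha\in\calR}\frac{S_n(\alpha)\eta(\xi_c-\alpha)}{\covol\Lambda_n'}
		\int w_n(c+v(t))e\big((\xi_c-\alpha)(t)\big)\dd t,
	\]
	with $\calR$ and $\eta$ as in Section \ref{sec:4}, and $S_n$ referring to $\Lambda_n'$. If $r=0$, nothing is
	changed.

	To check \eqref{eq:approx}, divide both inner expressions by the size of $(\Lambda_n',K_n')$. If one of them
	is at least $2^{-s}$ in modulus, then by Lemma \ref{lem:weyl} we have $\xi_c=\alpha+\theta$ with height at
	most $2^{C_0s}$. Then $\alpha\in\calR$ and $|\theta_\beta|\lesssim2^{C_0s}N^{-\beta}$, so $\eta(\theta)=1$
	because $A$ is large. By Lemma \ref{lem:weyl}(iii) the two expressions differ by
	$O(2^{2C_0s}/L)=O(2^{-s})$.

	\medskip\noindent
	{\bf Reduction to one profile.} We are going to show that for $(2\nu)'<q<2\nu$ and $\varepsilon>0$
	\begin{equation}
		\label{eq:goal}
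		\Big\|\sup_n|m_n^s(D)f|\Big\|_{\ell^q}\lesssim2^{\varepsilon s}\|f\|_{\ell^q},\qquad
		\Big\|\sup_n|(m_n^{s+1}-m_n^s)(D)f|\Big\|_{\ell^2}\lesssim s^C2^{-s/2}\|f\|_{\ell^2}.
	\end{equation}
	At the cost of a factor $O(s)$ we may restrict $n$ to the intersection of a block of level $s$ with a block
	of level $s+1$. The flag of a reduced basis of its first pair passes through the spaces $E'$ and $E$ of both
	levels. We apply Lemma \ref{lem:coord} with this flag. The inserted pairs lie between the original ones, so
	the above construction and \eqref{eq:approx} apply to them too. For each of the two levels there are
	$O(R^2)$ steps of type greater than $r'$, and $O(1)$ steps of type greater than $r$. By cutting the interval
	again we may assume that there are none of the latter.

	The function $w_n\circ y_n^{-1}$ is supported in $[-1,1]^k$ and has $C^{k+2}$ norm $O(1)$. Expanding it in a
	Fourier series of period $4$ and multiplying by a fixed cutoff, we get
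	\[
		w_n=\vol(K_n)|\det y_n|\sum_{l\in\ZZ^k}\gamma_{n,l}\,W_l\circ y_n,\qquad
		|\gamma_{n,l}|\lesssim(1+|l|)^{-k-1},
	\]
	with profiles $W_l$ independent of $n$. Here $\vol(K_n)|\det y_n|\simeq1$. We may therefore assume that
	$w_n=\vol(K_n)|\det y_n|\,W\circ y_n$ for a single profile $W$ and all $n$, including the inserted indices.
	The coordinates $y_{n,i}$ with $i>r$ are independent of $n$ and vanish on $E$. Hence
	\begin{equation}
		\label{eq:slices}
		m_n^s(\xi)=\gamma\sum_{c\in\calC}e(\xi(c))M_n^c(\xi_c),
	\end{equation}
	where $\gamma\simeq|\calC|^{-1}$ does not depend on $n$. Here $M_n^c$ is the multiplier of Section \ref{sec:4}
	for the chain $(\Lambda_n',K_n')$, with coordinates $(y_{n,i}\circ v:i\le r)$, profile
	$W(\,\cdot\,,(y_{n,i}(c))_{i>r})$ and $o_n=(y_{n,i}(c))_{i\le r}$. We write $\Omega_n^{c,j}$ for its sets
	$\Omega_n^j$.

	The linear map $\xi\mapsto\xi_c$ is onto $\RR^{\Gamma_r}$ and has an integer matrix. Its transpose sends
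	$P_r(t)$ to $P_k(c+v(t))-P_k(c)$, so it embeds $\HH$ in $\ZZ^{\Gamma_k}$. We can thus apply
	Theorem \ref{th:multi} on each coset of the image. The first estimate in \eqref{eq:goal} follows from
	\eqref{eq:multi1} and \eqref{eq:slices}.

	\medskip\noindent
	{\bf Counting the relevant steps.} We claim that for every $\xi\in\RR^{\Gamma_k}$ and every integer $j\ge s/2$
	\begin{equation}
		\label{eq:count}
		\#\big\{n:\xi_c\in\Omega_n^{c,j}\text{ for some }c\in\calC\big\}\lesssim j^k.
	\end{equation}
	Discard those $c$ for which there is no such $n$. For the others write $\xi_c=\alpha_c+\theta_c$ with
	$\alpha_c\in\calR$ and $\eta(\theta_c)\ne0$, and let $b_c+1$ be the last $n$ with $\xi_c\in\Omega_n^{c,j}$. By
	Lemma \ref{lem:incr}, $(\alpha_c,\theta_c)$ has height at most $2^{Cj}$ at the index $b_c$.

	The polynomial $\xi_c$ depends linearly on the integer vector $\langle c\rangle$ of all monomials of degree at
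	most $d$ in $c_{r+1},\ldots,c_k$. List the points $c$ in order of decreasing $b_c$, and let
	$c^1,c^2,\ldots$ be those for which $\langle c\rangle$ is not in the span of the preceding vectors. There are
	$O(1)$ of them. By Cramer's rule, for every $c$ there is $i$ such that $b_c\le b_{c^i}\le\ldots\le b_{c^1}$ and
	\[
		a_0\xi_c=a_1\xi_{c^1}+\ldots+a_i\xi_{c^i}.
	\]
	Here $a_0\ge1$ depends only on $i$, and by \eqref{eq:gap} all the $a_l$ are integers of size $O(L^{C_1/A})$
	with $C_1=C_1(k,d)$. The entries of the vector
	\[
		a_0\alpha_c-\sum_{l=1}^ia_l\alpha_{c^l}=-a_0\theta_c+\sum_{l=1}^ia_l\theta_{c^l}
	\]
	have denominators at most $L^{(i+1)/A}$ and size $O(L^{C_1/A-1/2})$. Since $A$ is large, both sides vanish.

	Let $b=b_{c^i}$. As $L\le2^{Cj}$, we conclude that $|\theta_c|_{K_b'}\le2^{Cj}$, and that the denominator of
	$\alpha_c$ for $\Lambda_b'$ divides a number $q_i\le2^{Cj}$ which does not depend on $c$. Now suppose that
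	$\xi_c\in\Omega_n^{c,j}$ and $n\ne b+1$, so that $n\le b$. If $n$ is a real step, then Lemma \ref{lem:incr} and
	\eqref{eq:markov} give $\|u_n\|_{K_b'}\ge2^{-Cj}$. By Lemma \ref{lem:real} there are $O(j^k)$ such steps. If
	$n$ is a lattice step, then $\Lambda_n'\setminus\Lambda_{n-1}'$ does not meet $q_i\Lambda_b'$, again by
	Lemma \ref{lem:incr}. Hence the image of the lattice in $\Lambda_b'/q_i\Lambda_b'$ grows at this step, which
	can happen $O(j)$ times. These conditions on $n$ depend only on $i$, and \eqref{eq:count} follows.

	\medskip\noindent
	{\bf The $\ell^2$ estimate.} Let $\EE_c$ denote the mean of the uniform averages over the sets $\calC$ of
	levels $s$ and $s+1$. We show that any multipliers $a_n$ with
	\begin{equation}
		\label{eq:hyp}
		|a_n(\xi)|\lesssim2^{-s},\qquad
		|a_n(\xi)-a_{n-1}(\xi)|\le C_2\,\EE_c|M_n^c(\xi_c)-M_{n-1}^c(\xi_c)|
	\end{equation}
	satisfy
	\begin{equation}
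		\label{eq:gain}
		\Big\|\sup_n|a_n(D)f|\Big\|_{\ell^2}\lesssim s^C2^{-s/2}\|f\|_{\ell^2}.
	\end{equation}
	The first term of the sequence is handled by Plancherel's theorem. We split the increments according to
	their size, $a_n-a_{n-1}=\sum_{j\ge s}d_n^j$, so that $2C_22^{-j}<|d_n^j|\lesssim2^{-j}$ wherever $d_n^j\ne0$.
	At such points \eqref{eq:hyp} and the bound $|M_n^c|\lesssim1$ imply that
	\[
		\pi_n(\xi)=\EE_c\ind{\Omega_n^{c,j}}(\xi_c)\gtrsim2^{-j}.
	\]
	Let $\calF f_n^c(\xi)=d_n^j(\xi)\pi_n(\xi)^{-1}\ind{\Omega_n^{c,j}}(\xi_c)\calF f(\xi)$, with $0/0=0$. Then
	$d_n^j(D)f=\EE_cf_n^c$, and by \eqref{eq:count}
	\[
		\EE_c\sum_n\|f_n^c\|_{\ell^2}^2=\int\sum_n\frac{|d_n^j|^2}{\pi_n}|\calF f|^2
		\lesssim j^k2^{-j}\|f\|_{\ell^2}^2.
	\]
	Applying \eqref{eq:multi2} for each $c$, and then the Cauchy--Schwarz inequality, we obtain
	\[
		\Big\|\sup_b\Big|\sum_{n\le b}d_n^j(D)f\Big|\Big\|_{\ell^2}\lesssim j^C2^{-j/2}\|f\|_{\ell^2}.
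	\]
	Summation over $j\ge s$ gives \eqref{eq:gain}.

	\medskip\noindent
	{\bf Conclusion.} By \eqref{eq:approx} and \eqref{eq:slices}, the multipliers $a_n=m_n^{s+1}-m_n^s$ satisfy
	\eqref{eq:hyp}. This proves \eqref{eq:goal} for all smooth weights. Since
	$m_n=m_n^1+\sum_{s\ge1}(m_n^{s+1}-m_n^s)$, inequality \eqref{eq:smooth} follows by interpolation.

	For \eqref{eq:minor}, fix $s$ and take $Z=L_{k+1}$. By Lemma \ref{lem:weyl}(ii) and \eqref{eq:approx}, we have
	$|m_n^s|\lesssim2^{-s}$ outside $\frakM(Z)$ for every profile. Thus \eqref{eq:gain} applies to $m_n^s$
	multiplied by the indicator of the complement of $\frakM(Z)$. Summing over the intervals and the profiles,
	and adding the differences of the higher levels, we get \eqref{eq:minor} with the constant
	$O(s^C2^{-s/2})$. This is at most $\varepsilon$ if $s$ is large.
\end{proof}

\section{Polynomial Tempelman theorem}
\label{sec:6}
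We return to the setting of the introduction, where $K_n$ need not be symmetric. Translating by a point of
$F_1$ and composing $f$ with a fixed $T^h$, we may assume that $0\in F_1$ and $P(0)=0$. We may also assume that
$H$ is generated by $P(G)$, so that it is countable.

When only finitely many $n$ are involved, we identify the last lattice with $\ZZ^k$. Let
$H_0\subseteq\ZZ^{\Gamma_k}$ be the group generated by $P_k(\ZZ^k)$. We have
$P(x)=\sum_\beta\binom x\beta h_\beta$ with $h_\beta\in H$, and each $\binom x\beta$ is a linear form in $P_k(x)$
which is integer-valued on $H_0$. Hence $P=\pi\circ P_k$ for a homomorphism $\pi:H_0\to H$. By Calder\'on's
principle \cite{cal}, maximal inequalities for convolutions with kernels in $\ell^1(H_0)$ pass to $X$ with the
same constants.

Suppose that $K_n$ has an interior point, and let $B_n$ be the closure of $K_n-K_n$. From now on, norms,
lengths and sizes refer to the pairs $(\Lambda_n,2B_n)$. By John's theorem, $K_n$ contains a translate of $cB_n$
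with $c=c(k)>0$. Dilating $K_n$ about the centre of this translate by $1\pm O(\delta)$, we see that
$\vol(\partial K_n+2\delta B_n)\lesssim\delta\vol B_n$. Therefore, if $0<\delta<1$ and $C_3$ is a large constant,
\begin{equation}
	\label{eq:bdry}
	|F_n|\simeq\sz_n,\qquad|\Lambda_n\cap(\partial K_n+\delta B_n)|\lesssim\delta\sz_n
	\qquad\text{whenever }N_k\ge C_3/\delta.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:A}]
	We may assume that $p<\infty$, that $f\ge0$, and that there are finitely many $n$. We argue by induction on
	$k$, the case $k=0$ being trivial. Replacing each $K_n$ by a small neighbourhood of the convex hull of $F_n$,
	with a common radius, we may assume that $K_n$ has an interior point.

	For the indices with $N_k\ge2C_3$, choose nonnegative smooth weights supported in $2B_n$ with $w_n\gtrsim1$ on
	$B_n$. The required bound follows from \eqref{eq:bdry} and \eqref{eq:smooth}.

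	The other indices form an initial interval, ending at some $b$. By \eqref{eq:red}, the last coordinate with
	respect to a reduced basis of $(\Lambda_b,2B_b)$ takes $O(1)$ values on $F_b$. So all $F_n$ with $n\le b$ are
	covered by the same $O(1)$ parallel hyperplanes, and $A_nf$ is at most the sum of the averages over the
	nonempty slices. Starting from the index at which it becomes nonempty, and after a translation, each slice
	gives a sequence of the same kind in dimension $k-1$. The inductive hypothesis completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
	By Theorem \ref{thm:A}, density and dominated convergence, it suffices to prove almost everywhere convergence
	for a dense set of $f\in L^2(X)$. By \eqref{eq:inr}, $\|x\|_n\to0$ for every $x\in\RR^k$, and all the lengths
	tend to infinity. In particular, \eqref{eq:bdry} shows that $(F_n)$ is a F{\o}lner sequence in $G$.

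	Let $\frakM_n(Z)$ be the set of $\chi\in\widehat H$ such that $\chi\circ P=e(\alpha+\theta)$ on $\Lambda_n$ for
	some $(\alpha,\theta)$ of height at most $Z$ for $(\Lambda_n,2B_n)$. These sets are compact and decrease with
	$n$. Let $\mathfrak P(Z)=\bigcap_n\frakM_n(Z)$. By the spectral theorem it is enough to consider two cases.

	\medskip\noindent
	{\bf The spectral measure of $f$ is carried by some $\mathfrak P(Z)$.} Let $\chi\in\mathfrak P(Z)$ and
	$x,u\in G$. For all large $n$ we have
	\[
		\chi\big(P(x+Z!u)-P(x)\big)=e\big(\theta_n(x+Z!u)-\theta_n(x)\big)
	\]
	with $|\theta_n|_{2B_n}\le Z$. By \eqref{eq:markov} the right-hand side tends to $1$. Hence $f\circ T^{P(x)}$
	depends only on the class of $x$ in the finite group $G/Z!G$. A F{\o}lner sequence is equidistributed among
	these classes, so $A_nf$ converges almost everywhere.

	\medskip\noindent
	{\bf The spectral measure of $f$ vanishes on every $\mathfrak P(Z)$.} For smooth weights $w_n$ let
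	\[
		A_n^wf=\frac1{\sz_n}\sum_{x\in\Lambda_n}w_n(x)\,f\circ T^{P(x)}.
	\]
	Given $\varepsilon>0$, take $Z$ from Theorem \ref{th:smooth}. If $n_0$ is large, then the lengths are at least
	$Z$ for $n\ge n_0$, and $f=f'+f''$, where $\|f''\|_{L^2}\le\varepsilon\|f\|_{L^2}$ and the spectral measure of
	$f'$ vanishes on $\frakM_{n_0}(Z)$.

	Consider a finite range $n_0\le n\le n_1$. For the corresponding action of $H_0$, the spectral measure of
	$f'$ vanishes on the compact image of $\frakM(Z)$ in $\widehat{H_0}$. Thus $f'$ is an $L^2$ limit of functions
	$\sum_hg(h)f'\circ T^{\pi(h)}$, where the symbol of $g\in\ell^1(H_0)$ is bounded by $1$ and vanishes on that
	image. We transfer \eqref{eq:minor} for the products of $m_n$ with these symbols, pass to the limit, and let
	$n_1\to\infty$. Together with \eqref{eq:smooth} for $f''$, this gives
	\[
		\Big\|\sup_{n\ge n_0}|A_n^wf|\Big\|_{L^2}\lesssim\varepsilon\|f\|_{L^2}.
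	\]
	Hence $A_n^wf\to0$ almost everywhere.

	Now let $w_n$ be the convolution of $\ind{K_n}$ with a smooth probability density supported in $\delta B_n$,
	obtained from a fixed one by means of the John ellipsoid. Up to a factor depending on $\delta$, this is a
	smooth weight, and it agrees with $\ind{K_n}$ outside $\partial K_n+\delta B_n$. By \eqref{eq:bdry} and
	H\"older's inequality,
	\[
		\limsup_{n\to\infty}|A_nf|\lesssim\delta^{1/3}\sup_n
		\Big(\frac1{|\Lambda_n\cap2B_n|}\sum_{x\in\Lambda_n\cap2B_n}|f|^{3/2}\circ T^{P(x)}\Big)^{2/3}.
	\]
	The supremum is finite almost everywhere by Theorem \ref{thm:A} with $p=4/3$. Letting $\delta\to0$ we get
	$A_nf\to0$ almost everywhere.

	\medskip
	Finally, if $G=\QQ^k$, then $Z!G=G$, so $\mathfrak P(Z)=\{\chi:\chi\circ P=1\}$ for every $Z$. The limit is then
	the orthogonal projection onto the functions invariant under all $T^{P(x)}$, as claimed.
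\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
	Let $H=\RR^m$ act on itself by translations, let $\Lambda_n=q_n^{-1}\ZZ^k$, and let every $K_n$ be one fixed
	cube containing $K$ and the origin. By Theorem \ref{thm:A} the maximal function of the Riemann sums is
	bounded on $L^p(\RR^m)$, and by Minkowski's inequality so is the integral. For continuous functions with
	compact support the convergence holds everywhere, and the general case follows by density.
\end{proof}

\end{document}
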